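\documentclass[a4paper,reqno]{amsart}
\usepackage{amsfonts,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{wide,label=\emph{(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\R{{\mathbb R}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cL{{\mathcal L}}
\newcommand\cS{{\mathcal S}}
\newcommand\cX{{\mathcal X}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title[Prescribed characteristic set for NLW]{Solutions with prescribed set of characteristic points for the nonlinear wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

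\begin{document}

\begin{abstract}
We prove that any closed subset of any smooth compact hypersurface of $\R^N$ is exactly the set of characteristic points of the blow-up surface of a smooth solution of $\partial_{tt}u-\Delta u=u^p$. This holds for every $N\ge2$ and every odd $p\ge3$. At all other points the solution blows up like the ODE. The characteristic set is discrete in dimension one, by a theorem of Merle and Zaag. In higher dimensions it can therefore be an arbitrary closed hypersurface, a hypersurface with boundary, a single point, or a Cantor set of any dimension between $0$ and $N-1$. In each plane normal to the hypersurface, our solution is close to a sum of solitons with alternating signs. Outside the prescribed set, one soliton is made to decay and its two neighbors merge. Smoothing the tangential part of the equation yields an ansatz with an error of infinite order, which is then removed by a backward energy estimate.
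\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}
This paper concerns the focusing wave equation
\begin{equation}\label{wave}
\partial_{tt}u-\Delta u=u^p,\quad (t,X)\in\R\times\R^N,
\end{equation}
where $p\ge3$ is an odd integer. No relation between $p$ and $N$ is assumed. We set
\[
\alpha=\frac2{p-1}\in(0,1],\quad \kappa=(\alpha(\alpha+1))^{\frac1{p-1}},\quad
\phi(\tau)=\kappa\tau^{-\alpha},\quad Q(\zeta)=\kappa(\cosh\zeta)^{-\alpha}.
\]
A solution with smooth data at $t=0$ which is not global exists below a $1$-Lipschitz graph $t=T(X)$, its \emph{blow-up surface}. A point $X_0$ is \emph{non-characteristic} if $T(X)\ge T(X_0)-c|X-X_0|$ near $X_0$ for some $c<1$. Otherwise it is \emph{characteristic}. We denote by $\cS$ the set of characteristic points. The simplest non-characteristic points are the \emph{ODE points}, where $u$ is asymptotic to a Lorentz transform of $\pm\phi(T(X_0)-t)$; see Definition~\ref{d:ode}.

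Cazenave, Martel and Zhao~\cite{CMZ} showed that a space-like piece of the blow-up surface can be prescribed. We address the complementary question: which sets can be the characteristic part of a blow-up surface?

\begin{thm}\label{TH}
Let $N\ge2$ and let $p\ge3$ be odd. Let $\Sigma$ be the boundary of a smooth bounded open subset of $\R^N$, with outer unit normal $\nu$, and let $K\subset\Sigma$ be any closed set. For every small $h>0$ there exist initial data in $C^\infty(\R^N)$, constant outside a ball, such that the solution of \eqref{wave} blows up and
\[
\cS=K .
\]
More precisely, the following hold with $k=3$.
\begin{enumerate}
\item Every point of $\R^N\setminus K$ is an ODE point.
\item If $y\in K$, then $T(y+r\nu(y))=h-|r|+o(r)$ as $r\to0$.
\item If $y\in K$, there exist $z_1(s),\dots,z_k(s)$ such that, as $s\to\infty$, $z_{j+1}-z_j\to\infty$ and, uniformly for $|\zeta|\le s/2$,
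\[
(he^{-s})^\alpha u\big(h-he^{-s}\cosh\zeta,\ y+he^{-s}\sinh\zeta\,\nu(y)\big)-\sum_{j=1}^k(-1)^{k-j}Q(\zeta-z_j(s))\to0 .
\]
\end{enumerate}
If $K=\Sigma$, the same statement holds with any prescribed integer $k\ge2$.
\end{thm}

Thus every compact smooth hypersurface, for instance every smooth closed curve in the plane, is a characteristic set. So is every compact subset of a hyperplane. In particular $\cS$ can be a single point, a convergent sequence, an arc with end points, or a Cantor set of any Hausdorff dimension in $[0,N-1]$.

\begin{rem}
Cutting off the data far away gives data in $C^\infty_c(\R^N)$, hence of finite energy, for which the conclusions hold in an arbitrarily large ball. If $(N-2)p\le N+2$, then $\int_{|X-X_0|<T(X_0)-t}|u|^{p+1}$ does not tend to $0$ at an ODE point $X_0$. ODE points are dense in this ball, so there $T$ is also the blow-up surface in the $H^1\times L^2$ sense of~\cite{CMZ}.
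\end{rem}

\begin{rem}
Our solutions change sign, and the proof uses derivatives of all orders. This is why $p$ is an odd integer. We do not treat $|u|^{p-1}u$ for other $p$.
\end{rem}

\subsection{The maximal influence domain and ODE points}
An open subset of $[0,\infty)\times\R^N$ is an influence domain if it contains the backward light cone of each of its points. The set $\{0\le t<T(X)\}$ is the union of all influence domains carrying a smooth solution with the given data; see~\cite{Al}. Solutions are always extended maximally to the future. By uniqueness in light cones, this extension can be computed from the Cauchy data on any space-like ball in the domain, in any inertial frame. We use this fact, and continuous dependence on compact subsets of the domain, without further comment.

\begin{defn}\label{d:ode}
A point $X_0$ is an ODE point if there exist $R>1$ and $d\in\R^N$, $|d|<1/R$, such that $u$ is defined in $\{|X-X_0|<R(T(X_0)-t)\}$ for $t$ close to $T(X_0)$, and
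\[
\lambda^\alpha u(T(X_0)-\lambda\tau,X_0+\lambda X)\to\pm\kappa(1-|d|^2)^{\frac\alpha2}(\tau+d\cdot X)^{-\alpha}\quad\text{as }\lambda\downarrow0,
\]
locally uniformly in $\{|X|<R\tau\}$. We then also call $(T(X_0),X_0)$ an ODE point.
\end{defn}

This notion is invariant under dilations and under Poincar\'e transformations that preserve the time orientation. Here and below, the variable $\tau$ \emph{decreases} towards the future. We rely on two known results.

\begin{thm}[Merle and Zaag]\label{t:MZ}
Let $N=1$, and let $u$ be a blow-up solution with data uniformly locally in $H^1\times L^2$. If $u\ge0$ near $(T(x_0),x_0)$, then $x_0$ is an ODE point.
\end{thm}

Indeed, $x_0$ is non-characteristic by \cite[Theorem~4]{MZ3}. The convergence then follows from \cite[Corollary~4]{MZ1} and \cite[Lemma~2.2]{MZ2}; see also \cite[Section~1.1]{MZ3}.

\begin{thm}[Ostermann]\label{t:Os}
Let $R>1$ and $a>0$. There exists $a'>0$ with the following property. Suppose that the Cauchy data at $\tau=1$ of a smooth solution differ from those of $\phi$ by at most $a'$ in $H^N\times H^{N-1}$ of the ball $\{|X|<R(1+a)\}$. Then $X=0$ is an ODE point, and blowup occurs there at a time $|\tau|\le a$.
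\end{thm}

This is \cite[Theorem~1.1]{Os}, combined with an extension of the data and finite speed of propagation.

\subsection{Previous results}
Solutions with a prescribed space-like blow-up surface were constructed in \cite{KiLi,Ki,KV,CMZ}, and recently for all $N$ and $p$ by Kadar and Li~\cite{KL}, who also prove their stability. The set of points that blow up first can be any compact set~\cite{KV,CMZ0}. All these results concern non-characteristic points.

Caffarelli and Friedman~\cite{CF} excluded characteristic points under positivity assumptions. For $N=1$, Merle and Zaag showed that such points exist. They also showed that near each of them the solution splits into $k\ge2$ solitons with alternating signs~\cite{MZ3}, and that $\cS$ is discrete~\cite{MZ4}. C\^ote and Zaag~\cite{CZ} proved that every $k\ge2$ occurs.

Much less is known for $N\ge2$; see the introduction of~\cite{MZ6} and the survey~\cite{Za}. One-dimensional and radial solutions give hyperplanes and spheres of characteristic points~\cite{MZ3,MZ5,CZ}. For $N=2$ and $1<p<5$, Merle and Zaag~\cite{MZ7} used discrete symmetries to construct a pyramid-shaped blow-up surface whose vertex is an isolated characteristic point. To our knowledge these were the only known shapes of $\cS$, up to symmetries of the equation and the addition of dummy variables. Merle and Zaag have conjectured that $\cS$ has locally finite $(N-1)$-dimensional measure; see~\cite{MZ5}. We do not address this bound. Theorem~\ref{TH} shows that, even for smooth data, $\cS$ need not be a locally finite union of manifolds, nor have integer dimension.

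\subsection{Strategy of the proof of Theorem~\ref{TH}}
The past of $\{h\}\times\Sigma$ is a wedge. In hyperbolic coordinates $(s,\zeta)$ on the planes normal to $\{h\}\times\Sigma$, equation \eqref{wave} becomes a family of one-dimensional damped Klein--Gordon equations indexed by $y\in\Sigma$. They are coupled by a term $h^2e^{-2s}\Delta_y$. Solitons of opposite signs repel each other, and solitons of the same sign attract. The Toda system governing their positions comes from \cite{MZ3,CZ}; see \cite{CMY} for the Klein--Gordon setting.

We start from three solitons with signs $+,-,+$. For $y\in K$ they persist for all $s$. For $y\notin K$, we make the middle one decay at a time $s_1(y)$, which tends to infinity as $y$ approaches $K$. (The collapse of one soliton in a multi-soliton is studied in~\cite{IN}.) The two others then approach each other, and reach a fixed distance at a time $s_2(y)$.

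As in~\cite{CMZ}, we correct an accurate ansatz by an energy estimate starting from the singularity. However, our ansatz is not given by an expansion. The unstable modes must be solved backward in $s$ and the other modes forward, and in such a scheme the coupling term loses derivatives. We therefore insert in it a smoothing operator of Nash--Moser type, at frequency $e^{s/2}$, and solve the smoothed equation by a Lyapunov--Perron argument. The key point is that all $y$-derivatives of this solution grow more slowly than any exponential (Section~\ref{s2}). Hence the smoothing creates an error that decays faster than any exponential, and this error can be removed (Section~\ref{s3}).

It remains to show that there are no other characteristic points (Section~\ref{s4}). Almost all of the blow-up surface lies outside the wedge. We reach it by an induction on scales along the null generators of the boundary of the wedge. The merging at time $s_2(y)$ is not perturbative. We treat it by compactness, showing that the limit is a nonnegative one-dimensional solution.

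\subsection{Notation}
We fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Since $\chi\ge0$, we have $|\chi'|\lesssim\chi^{1/2}$. The scalar product and norm of $L^2(\R_\zeta)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$, and $(g\otimes g)q=\langle q,g\rangle g$. We fix $k\ge2$, with $k=3$ unless $K=\Sigma$, and we set $e_j=(-1)^{k-j}$.

We use four parameters
\[
1\gg\delta\gg\delta'\gg\varepsilon\gg h>0,
\]
each chosen small in terms of the preceding ones. In Section~\ref{s2}, implicit constants are independent of all four. Constants denoted $C_*$, and all constants in Sections~\ref{s3} and~\ref{s4}, may depend on $\delta,\delta',\varepsilon$ and on the order of the estimate. They never depend on $h$, $s$ or $y$.

\section{Blow up ansatz}\label{s2}

\subsection{Change of variables}
Near $\Sigma$ we write $X=y+r\nu(y)$ with $y\in\Sigma$. Let $g_r$ be the metric on $\Sigma$ induced by the parallel hypersurface at signed distance $r$. Define $m(r,y)>0$ by $d\mathrm{vol}_{g_r}=m^{-2}d\mathrm{vol}_{g_0}$. Then $m(0,y)=1$ and
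\[
\Delta(mv)=m(\partial_{rr}v+D_rv),
\]
where $D_r$ is a differential operator on $\Sigma$ with principal part $\Delta_{g_r}$. Setting
\begin{equation}\label{uv}
t=h(1-\tau),\quad r=hx,\quad u=h^{-\alpha}m(hx,y)\,v(\tau,x,y),
\end{equation}
we transform \eqref{wave} into
\begin{equation}\label{eqv}
\partial_{\tau\tau}v-\partial_{xx}v=m(hx,y)^{p-1}v^p+h^2D_{hx}v .
\end{equation}
Let $\xi=\tau-x$ and $\eta=\tau+x$. In the wedge $\{\xi>0,\ \eta>0\}$ we put
\[
\xi=e^{-s-\zeta},\quad\eta=e^{-s+\zeta},\quad v=e^{\alpha s}W(s,\zeta,y),\quad P=(\partial_s+\alpha)^2-\partial_\zeta^2 .
\]
Then \eqref{eqv} reads $PW=m^{p-1}W^p+h^2e^{-2s}D_{hx}W$. The part $\tau\le1$ of the wedge is contained in $\{s\ge0\}$.

To work on all of $[0,\infty)\times\R\times\Sigma$, we set
\[
\theta=\chi(\tau/2),\quad M=m(hx\theta,y)^{p-1},\quad D=D_{hx\theta}.
\]
The functions $\theta$ and $M$ and the coefficients of $D$ are bounded, together with all their derivatives in $(s,\zeta,y)$. Moreover
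\begin{equation}\label{M}
|M-1|\lesssim h\min(1,e^{-s+|\zeta|}).
\end{equation}
We also fix smoothing operators $\Pi_s$, acting on functions on $\Sigma$ with values in a Banach space, such that for all integers $i,l,n\ge0$,
\begin{equation}\label{Pi}
\|(\partial_s^i\Pi_s)w\|_{C^{n+l}}\lesssim e^{\frac{ls}2}\|w\|_{C^n},\quad
\|(\partial_s^i(1-\Pi_s))w\|_{C^n}\lesssim e^{-\frac{ls}2}\|w\|_{C^{n+l}} .
\end{equation}
They are obtained as usual by convolution in charts at scale $e^{-s/2}$, with a Schwartz kernel whose Fourier transform equals $1$ near $0$. Our ansatz will solve
\begin{equation}\label{eqW}
PW=MW^p+H+\cA,\quad H=h^2\theta e^{-2s}D\Pi_sW .
\end{equation}
The artificial force $\cA$ prevents the solitons from colliding. It vanishes in the region where the ansatz is eventually used.

\subsection{First blow up ansatz}
Choose $\psi\in C^\infty(\Sigma,[0,1])$ with zero set $K$, and let
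\[
s_1(y)=|\log h|+\frac1{\psi(y)}\in(0,\infty],\quad\mu(y)=e^{-s_1(y)} .
\]
The function $\mu$ is smooth, and $\mu\equiv0$ if $k\ne3$. For $z\in\R^k$ we define
\[
R_j=Q(\zeta-z_j)\ \ (j\neq2),\quad R_2=\kappa\big(\cosh(\zeta-z_2)+\mu e^s\big)^{-\alpha},
\]
\[
W_0=\sum_je_jR_j,\quad V=p\sum_jR_j^{p-1}.
\]
For constant $z$, each $R_j$ solves $PR_j=R_j^p$, because it represents a Lorentz transform of $\phi(\tau)$ or of $\phi(\tau+\mu)$. Note that $R_2$ decays for $s>s_1$. The size of the interactions is measured by
\begin{equation}\label{J}
J=\sum_{j<k}\big(e^{z_{j+1}-z_j}+\mu e^s\big)^{-\alpha}+e^{-\alpha(z_k-z_1)} .
\end{equation}
As a function of $(s,z)$, it satisfies $\partial_sJ\le0$, and all its derivatives are $O(J)$. Likewise all derivatives of $R_j$ in $(s,\zeta,z)$ are $O(R_j)$. From $\cosh(a+b)\ge e^{-|a|}\cosh b$ we get
\begin{equation}\label{RR}
R_iR_j\lesssim J\quad\text{if $i\ne j$ and $J\le1$}.
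\end{equation}
Since $p\ge3$, it follows that $\|W_0^p-\sum e_jR_j^p\|\lesssim J$ and $|pW_0^{p-1}-V|\lesssim J$.

The linearized operator
\[
L=-\partial_\zeta^2+\alpha^2-pQ^{p-1}=-\partial_\zeta^2+\alpha^2-(\alpha+1)(\alpha+2)(\cosh\zeta)^{-2}
\]
is of P\"oschl--Teller type. Since $\alpha\le1$, its spectrum below $\alpha^2$ consists of two simple eigenvalues. They are $-(2\alpha+1)$, with normalized eigenfunction $Y^*$ proportional to $(\cosh\zeta)^{-\alpha-1}$, and $0$, with eigenfunction $Q'$. We fix $\Gamma$ so large that $\Gamma\|Q'\|^2\ge1$ and
\begin{equation}\label{coer}
L+(2\alpha+1)\Gamma\,Y^*\otimes Y^*+2\alpha\Gamma\,Q'\otimes Q'\ge\alpha^2 .
\end{equation}
We then choose $\ell=\ell(\delta')$ and $Y,Z\in C_c^\infty((-\ell,\ell))$ with
\[
\|Y-Y^*\|_{H^3}+\|Z-Q'\|_{H^3}\le\delta' .
\]
The initial positions are $z_j^0=(j-\frac{k+1}2)d_0$, where $(k-1)e^{-\alpha d_0}=\varepsilon/10$.

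\subsection{Refined blow up ansatz}
In the next statement, $W_0$ and $J$ are evaluated at $z=z(s,y)$.

\begin{prop}\label{p:ans}
There exist smooth functions $z(s,y)$, $W(s,\zeta,y)$ and $\cA(s,\zeta,y)$, defined for $s\ge0$, which satisfy \eqref{eqW}, $z(0,y)=z^0$, and the following.
\begin{enumerate}
\item $|\partial_sz_j|\le\varepsilon^{1/2}$, $J\le2\varepsilon$ and $|W-W_0|\le\varepsilon^{1/2}$. The force $\cA$ is supported in $\{J\ge\varepsilon\}\cap\{\xi,\eta\le h^{1/2}\}$. Moreover $W=Q(\zeta-z_k^0)$ if $\zeta\ge s+z_k^0+\ell+2$, and $W=e_1Q(\zeta-z_1^0)$ if $-\zeta\ge s+z_k^0+\ell+2$.
\item For every derivative $\partial$ in $(s,\zeta,y)$, of any order, and every $\vartheta>0$,
\begin{equation}\label{temp}
\|\partial W(s,\cdot,y)\|+|\partial z(s,y)|\le C_*e^{\vartheta s}.
\end{equation}
Each derivative in $(s,\zeta)$ of $W-W_0$ and of $\partial_sz$ is bounded uniformly in $s,\zeta,y,h$, and tends to $0$ uniformly as $\varepsilon\to0$.
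\item Let $s_2(y)=\inf\{s:J(s,y)\ge\varepsilon/2\}$. If $y\in K$, then $s_2(y)=\infty$, and as $s\to\infty$,
\[
J\to0,\quad z_1\to-\infty,\quad z_k\to+\infty,\quad\|W-W_0\|_{L^\infty(\R)}\to0 .
\]
If $y\notin K$, then $s_2(y)<\infty$, and $s_2-s_1\to\infty$ as $h\to0$, uniformly in $y$.
\item As $h\to0$, $(W,z)$ converges locally uniformly to a limit $(\bar W,\bar z)$ independent of $y$. It solves $P\bar W=\bar W^p$, and it satisfies \emph{(i)}, \emph{(ii)} and the first case of \emph{(iii)}, with $\mu=0$.
\end{enumerate}
\end{prop}

\begin{proof}
A prime on a function of $(s,y)$ denotes $\partial_s$.

\medskip
\textbf{Step 1. A triangular system.}
Let $Y_j=Y(\zeta-z_j)$ and $Z_j=Z(\zeta-z_j)$. Let $\omega_j=1$ for $j\ne2$, and $\omega_2=\chi(\mu e^s/\delta)$. We look for
\[
W=W_0+w,\quad w=q+\sum_jb_j(s,y)Y_j,
\]
where $z,b,q$ solve
\begin{align}
z_j'&=-e_j\chi(J/\varepsilon)a_j,\quad a_j=\Gamma\omega_j\langle q,Z_j\rangle,\label{eqz}\\
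b_j'&=b_j+\Gamma\omega_j\langle q,Y_j\rangle,\label{eqb}\\
(P-V+\cF)q&=G,\label{eqq}
\end{align}
with
\[
\cF q=\Gamma\sum_j\Big(\big\langle(\partial_s+2\alpha+1)(\omega_jq),Y_j\big\rangle Y_j+\big\langle(\partial_s+2\alpha)(\omega_jq),Z_j\big\rangle Z_j\Big).
\]
No orthogonality condition is imposed. The term $\cF$ makes the equation for $q$ stable, and it is compensated by the motion of $b$ and $z$.

We now determine $G$. Let $A_j=(\partial_s+2\alpha)(\chi(J/\varepsilon)a_j)$. Let $\dot R_j$ be the $s$-derivative of $R_j$ at fixed $z$, which vanishes for $j\ne2$. By \eqref{eqz},
\[
P(e_jR_j)=e_jR_j^p+A_j\partial_\zeta R_j-2e_jz_j'\partial_\zeta\dot R_j+e_j(z_j')^2\partial_\zeta^2R_j .
\]
We compute $P(b_jY_j)$ using $\partial_s^2+2\alpha\partial_s=(\partial_s+2\alpha+1)(\partial_s-1)+2\alpha+1$ and \eqref{eqb}. Adding up, we find that \eqref{eqW} holds with
\begin{equation}\label{A}
\cA=\sum_j(A_j-a_j'-2\alpha a_j)Z_j,
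\end{equation}
provided that $G=G_0+H$, where
\begin{align*}
G_0&=MW^p-\sum_je_jR_j^p-Vw-\sum_j(G_{1,j}+G_{2,j}),\\
G_{1,j}&=A_j(\partial_\zeta R_j-Z_j)-2e_jz_j'\partial_\zeta\dot R_j+b_j\big((\alpha+1)^2-\partial_\zeta^2-V\big)Y_j,\\
G_{2,j}&=(z_j')^2\partial_\zeta^2(e_jR_j+b_jY_j)-(2b_j'z_j'-e_jb_jA_j)\partial_\zeta Y_j\\
&\quad-\Gamma\omega_jz_j'\big(\langle q,\partial_\zeta Y_j\rangle Y_j+\langle q,\partial_\zeta Z_j\rangle Z_j\big).
\end{align*}
We eliminate $z'$ and $b'$ by \eqref{eqz}--\eqref{eqb}. Then $G_0$ is a smooth $L^2$-valued function of $(s,y,z,U)$, where $U=(\vec q,b)$ and $\vec q=(q,\partial_sq)\in H^1\times L^2$.

The initial data are $z(0)=z^0$ and
\[
\vec q(0)=-\chi_+\sum_{j<k}e_j(R_j,\dot R_j)-\chi_-\sum_{j>1}e_j(R_j,\dot R_j),\quad\chi_\pm=1-\chi(\pm\zeta-z_k^0-\ell).
\]
Thus $\vec q(0)=O(\varepsilon)$ in every Sobolev norm. Its support does not meet those of the $Z_j$, so $z'(0)=0$. Therefore $W$ has the same Cauchy data as $Q(\zeta-z_k^0)$ for $\zeta\ge z_k^0+\ell+2$, and similarly on the left. We solve the system on $[0,S]$, with $S\le\infty$. The final condition is $b(S)=0$ if $S<\infty$, and $b$ bounded if $S=\infty$. In both cases $b_2=0$ for $\mu e^s\ge2\delta$, and we only consider $U$ with this property. All the estimates below are uniform in $S$.

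\medskip
\textbf{Step 2. Linear estimate.}
Write $\|\vec q\,\|$ for the $H^1\times L^2$ norm, and $\|U\|=\|\vec q\,\|+\sum|b_j|$. For a constant $B=B(\delta)\ge1$ to be determined, set
\[
|U|_s=\begin{cases}\|\vec q\,\|+|b_2|+B^{-1}\sum_{j\ne2}|b_j|&\text{if }\mu e^s\le2\delta,\\ B^{-1}\|U\|&\text{otherwise.}\end{cases}
\]
Let $z$ be any path with $|z_j'|\le\varepsilon^{1/2}$ and $J\le2\varepsilon$. Let $U$ solve \eqref{eqb}--\eqref{eqq} with a given right-hand side $G$. We allow an extra source $\beta_j$ in \eqref{eqb}, with $\beta_2=0$ for $\mu e^s\ge2\delta$. We claim that, for some $c=c(p,k)\in(0,\alpha/2]$,
\begin{equation}\label{lin}
|U(s)|_s\lesssim e^{-cs}\|\vec q(0)\|+\int_0^Se^{-c|s-s'|}\big(\|G(s')\|+|\beta(s')|\big)\,ds' .
\end{equation}

Outside the window $\delta\le\mu e^s\le1/\delta$ we have $\omega_2'=0$. There \eqref{eqq} has the form $\partial_s^2q+(2\alpha+\mathcal D)\partial_sq+\cL q=G$, where $\mathcal D\ge0$ is bounded and
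\[
\cL=-\partial_\zeta^2+\alpha^2-V+\Gamma\sum_j\omega_j\big((2\alpha+1)Y_j\otimes Y_j+2\alpha Z_j\otimes Z_j\big).
\]
Moreover $V=p\sum\omega_jQ^{p-1}(\zeta-z_j)+O(\delta)$, and the points $z_j$ with $\omega_j=1$ are at mutual distance $\gtrsim|\log\varepsilon|$. By \eqref{coer} and a partition of unity varying at that scale, $\langle\cL q,q\rangle\gtrsim\|q\|_{H^1}^2$. In addition $\partial_s\cL=O(\delta+\varepsilon^{1/2})$ on $L^2$. Hence, for a small fixed $c_0$, the energy
\[
E=\|\partial_sq\|^2+\langle\cL q,q\rangle+2c_0\langle q,\partial_sq\rangle\simeq\|\vec q\,\|^2
\]
satisfies $E'\le-2cE+CE^{1/2}\|G\|$.

In the window we only use $\frac d{ds}\|\vec q\,\|\lesssim\|\vec q\,\|+\|G\|$. The part $\delta\le\mu e^s\le2\delta$ has length $\log2$, and the whole window has length $2|\log\delta|$. So
\[
\|\vec q(s)\|\lesssim e^{-cs}\|\vec q(0)\|+\int_0^se^{-c(s-s')}\|G(s')\|\,ds'
\]
for $\mu e^s\le2\delta$, and the same holds later with an extra factor $B=\delta^{-C}$. Finally
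\[
b_j(s)=-\int_s^Se^{s-s'}\big(\Gamma\omega_j\langle q,Y_j\rangle+\beta_j\big)\,ds',
\]
and for $j=2$ only the times with $\mu e^{s'}\le2\delta$ contribute. This proves \eqref{lin}.

\medskip
\textbf{Step 3. Fixed point.}
We take $\delta'$ and $\varepsilon$ so small that $B\delta'+B^2\varepsilon^{1/4}\le\delta$. Suppose that $J\le6\varepsilon$, $\|U\|\le\varepsilon^{3/4}$ and $|z_j-z_j^0|\le\varepsilon^{1/2}s$. We claim that
\begin{align}
\Big\|G_0-\Big(W_0^p-\sum e_jR_j^p\Big)\Big\|&\lesssim\delta|U|_s+h^{\frac12}e^{-\frac s2},\label{G1}\\
\|\partial_UG_0\cdot\dot U\|\lesssim\delta|\dot U|_s,\qquad\|\partial_zG_0\|&\lesssim J+\|U\|+h^{\frac12}e^{-\frac s2}.\label{G2}
\end{align}
Indeed, $W^p-W_0^p-Vw$ and $G_{2,j}$ are $O(\varepsilon^{3/4}\|U\|)$. By \eqref{M} and the bound $Q^p\lesssim e^{-2|\zeta|}$,
\[
\|(M-1)W^p\|\lesssim he^{-s+\max|z_j|}+h\|U\| .
\]
Next, $|A_j|\lesssim\|\vec q\,\|$, since the derivatives of $\chi(J/\varepsilon)$ in $(s,z)$ are $O(1)$. For $j\neq2$, the equation of $Y^*$ and \eqref{RR} then give $\|G_{1,j}\|\lesssim(\delta'+J)\|U\|$. The term $G_{1,2}$ vanishes unless $\mu e^s\le2\delta$, and then it is $O(\delta(\|\vec q\,\|+|b_2|))$. This proves \eqref{G1}, and the same inspection gives \eqref{G2}. Finally, by \eqref{Pi},
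\begin{equation}\label{H}
\|H(s,\cdot,y)\|\lesssim h^2e^{-s}\sup_{y'}\|W(s,\cdot,y')\| .
\end{equation}

Let $\cX$ be the set of continuous pairs $(U,z)$ on $[0,S]\times\Sigma$ such that $|U|_s\le C_0\varepsilon$, $J\le2\varepsilon$, $z(0)=z^0$, and each $z_j$ is $\varepsilon^{1/2}$-Lipschitz in $s$. It is complete for the distance
\[
d=\sup_{s,y}e^{-cs/2}\big(|U^1-U^2|_s+\varepsilon^{1/4}|z^1-z^2|\big).
\]
Given $(U,z)\in\cX$, let $\tilde U$ solve \eqref{eqb}--\eqref{eqq}, with $G$ and the coefficients computed from $(U,z)$. Then let $\tilde z$ solve
\[
\tilde z_j'=-e_j\chi(J(s,\tilde z)/\varepsilon)\,\Gamma\omega_j\langle\tilde q,Z(\cdot-z_j)\rangle,\quad\tilde z(0)=z^0 .
\]
By \eqref{lin}, \eqref{G1} and \eqref{H}, $|\tilde U|_s\le C(\varepsilon+\delta C_0\varepsilon)\le C_0\varepsilon$ for a suitable $C_0$. Hence $|\tilde z_j'|\le\varepsilon^{1/2}$. Also $J(s,\tilde z)\le2\varepsilon$, because $\partial_sJ\le0$ and $\tilde z'=0$ when $J\ge2\varepsilon$. So $\cX$ is preserved.

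Consider two elements of $\cX$ at distance $d$. Each term of \eqref{J} is monotone along segments in $z$, so $J\le6\varepsilon$ between them and \eqref{G2} applies. The change in the coefficients of \eqref{eqb}--\eqref{eqq} produces sources of size $O(B\varepsilon|z^1-z^2|)$. Thus \eqref{lin} gives $|\tilde U^1-\tilde U^2|_s\lesssim\delta\,d\,e^{cs/2}$. Moreover
\[
|(\tilde z^1-\tilde z^2)'|\lesssim B|\tilde U^1-\tilde U^2|_s+\varepsilon^{1/2}\big(|z^1-z^2|+|\tilde z^1-\tilde z^2|\big),
\]
so $|\tilde z^1-\tilde z^2|\lesssim B\,d\,e^{cs/2}$. The map is therefore a contraction. We define $(W,z)$ by its fixed point for $S=\infty$.

For finite $S$, the map moves the restriction of this fixed point to $[0,S]$ by $O(e^{-cS/2})$. So the fixed points for finite $S$ converge to it as $S\to\infty$, locally uniformly in $s$. The construction also applies with $h=0$ and $\mu=0$, and defines $(\bar W,\bar z)$. On $[0,\frac12|\log h|]$ we have $\mu e^s\le h^{1/2}$, so on this interval the maps for $h$ and for $0$ differ by at most $C_*h^{1/2}$. This gives the convergence in (iv).

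\medskip
\textbf{Step 4. Motion of the solitons.}
Fix $y$, and let $S\le\infty$. Set $I_j=e^{-\alpha(z_{j+1}-z_j)}$ for $1\le j<k$, $I_0=I_k=0$, and
\[
I=\begin{cases}\sum_jI_j&\text{if }s<s_1,\\ e^{-\alpha(z_3-z_1)}&\text{if }s\ge s_1,\end{cases}\qquad
\rho=\varepsilon^{\frac13}\big(e^{-\frac{cs}8}+e^{-\frac{c|s-s_1|}8}\big).
\]
For $s<s_1$ we have $I/2\le J\le2I$. For $s\ge s_1$, the bound on $z'$ gives
\begin{equation}\label{ghost}
0\le J-I\le\sum_{j=1,2}e^{-\frac\alpha2(z_{j+1}-z_j+s-s_1)}\lesssim\varepsilon^{\frac12}e^{-\frac\alpha4(s-s_1)}\le\rho .
\end{equation}
Since $I\le4\varepsilon$, and $|I'|\le2\varepsilon^{1/2}I$ on each side of $s_1$,
\begin{equation}\label{conv}
\int_0^Se^{-\frac c2|s-s'|}(I+\rho)(s')\,ds'\lesssim(I+\rho)(s).
\end{equation}
We insert \eqref{G1} and \eqref{H} in \eqref{lin} and iterate. As $\delta$ is small, we obtain
\begin{equation}\label{U}
|U|_s\lesssim I+\rho .
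\end{equation}

Call an index $j$ \emph{active} if $s<s_1$ or $j\ne2$. Let $Q_j'=Q'(\zeta-z_j)$ and $F_j=\langle W_0^p-\sum e_iR_i^p,Q_j'\rangle$. By dominated convergence,
\[
\lim_{g\to\infty}e^{\alpha g}\int(Q^p)'(\zeta)Q(\zeta-g)\,d\zeta=-c_1,\quad c_1=\alpha2^\alpha\kappa\int Q^pe^{\alpha\zeta}\,d\zeta>0 .
\]
For active $j$ it follows that
\begin{equation}\label{F}
F_j=-c_1\sum_ie_i\sgn(z_i-z_j)e^{-\alpha|z_i-z_j|}+O(\delta I+\rho),
\end{equation}
where $i$ runs over the nearest active neighbors of $j$. To see this, expand $W_0^p$. By \eqref{RR}, the cross terms other than $pR_j^{p-1}e_iR_i$ contribute $O(J^{3/2})$. If $\mu e^s\le\delta$, then $R_2=(1+O(\delta))Q(\zeta-z_2)$. If $\delta\le\mu e^s\le1$, then $\varepsilon\le\rho$ and there is nothing to prove. If $s\ge s_1$, the terms containing $R_2$ are $O(\rho)$ by \eqref{ghost}.

Now let $j\ne2$, or $j=2$ and $\mu e^s\le\delta$. Put $f_0=\Gamma\langle q,Q_j'\rangle$, $f_1=\Gamma\langle\partial_sq,Q_j'\rangle$ and $\Gamma_1=\Gamma\|Q'\|^2$. We pair \eqref{eqq} with $Q_j'$, and use $LQ'=0$, $\langle Y^*,Q'\rangle=0$, \eqref{G1} and \eqref{U}. Up to errors $O(\delta I+\rho)$,
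\[
a_j=f_0,\quad f_0'=f_1,\quad f_1'=-(2\alpha+\Gamma_1)f_1-2\alpha\Gamma_1f_0+\Gamma F_j .
\]
This linear system has eigenvalues $-2\alpha$ and $-\Gamma_1$. The sum in \eqref{F} has derivative $O(\varepsilon^{1/2}I)$, apart from a jump $O(\varepsilon)$ at $s_1$. So Duhamel's formula and \eqref{conv} give $a_j=F_j/(2\alpha\|Q'\|^2)+O(\delta I+\rho)$. This also holds, trivially, for $j=2$ and $\delta\le\mu e^s\le1$. With $c_2=c_1/(2\alpha\|Q'\|^2)$, we conclude that
\begin{align}
z_j'&=\chi(J/\varepsilon)\big[c_2(I_{j-1}-I_j)+O(\delta I+\rho)\big]&&\text{for }s<s_1,\label{toda}\\
z_3'-z_1'&=\chi(J/\varepsilon)\big[-2c_2I+O(\delta I+\rho)\big]&&\text{for }s>s_1.\nonumber
\end{align}
For $s<s_1$ we have $\sum_jI_j(2I_j-I_{j-1}-I_{j+1})=\sum_{j=0}^{k-1}(I_{j+1}-I_j)^2\simeq I^2$. Therefore
\begin{equation}\label{logI}
(\log I)'=\sgn(s-s_1)\,\chi(J/\varepsilon)\big[c_3(s)I+O(\rho)\big],\quad c_3(s)\simeq1 .
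\end{equation}

Note that $\int\rho\lesssim\varepsilon^{1/3}$. For $s<s_1$, \eqref{logI} gives $I\le\varepsilon/5$, hence $J\le2\varepsilon/5$ and $\chi(J/\varepsilon)=1$. Integrating the equation for $1/I$, we then get $I\simeq(\varepsilon^{-1}+s)^{-1}$. For $s>s_1$ we multiply \eqref{logI} by $I$ and integrate. Altogether,
\begin{equation}\label{L2}
\int_0^S\chi(J/\varepsilon)(I+\rho)^2\,ds\lesssim1 .
\end{equation}

Let $S=\infty$. If $y\in K$, then $J\to0$, and $U\to0$ by \eqref{U}. By \eqref{toda}, $\sum(j-1)z_j'=c_2I+O(\delta I+\rho)$, and $\int I=\infty$. So $z_k=\max z_j\to+\infty$, and in the same way $z_1\to-\infty$.

If $y\notin K$ and $s_2=\infty$, then $(1/I)'\le-C^{-1}+C\rho/I$ for all $s>s_1$. This would make $1/I$ negative, so $s_2<\infty$. Moreover $J(s_1)\lesssim|\log h|^{-1}$ and $J'\le2\varepsilon^{1/2}J$, so $s_2-s_1\to\infty$ as $h\to0$. This proves (iii).

By \eqref{A}, on the support of $\cA$ we have $J\ge\varepsilon$, hence $s\ge|\log h|$, and $|\zeta|\le z_k^0+\ell+\varepsilon^{1/2}s\le s/2$. In the region $|\zeta|\ge s+z_k^0+\ell+2$ we have $\tau\ge4$, so \eqref{eqW} reduces there to $PW=W^p$. Finite speed of propagation now completes the proof of (i).

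\medskip
\textbf{Step 5. Regularity.}
Let $S<\infty$. The term $H$ is smooth in $y$, thanks to $\Pi_s$. Regard it as given. Then for each $y$, $(U,z)(\cdot,y)$ is a fixed point of a smooth map depending smoothly on $y$. By Step~3, the differential of this map has spectral radius less than $1$. So $(U,z)$ is smooth in $y$, by the implicit function theorem.

Call a quantity \emph{tempered} if it is bounded by $C_*e^{\vartheta s}$ for every $\vartheta>0$, uniformly in $S$. Products of tempered quantities are tempered. The system depends explicitly on $y$ through $M$, $D$ and $s_1$. Every derivative of $R_2$, $\omega_2$ or $\chi(J/\varepsilon)$ involving $\partial_{s_1}$ is at most $C_*e^{-\alpha|s-s_1|/2}$, in any Sobolev norm in the case of $R_2$. Also $|\partial_y^ns_1|\le C_*s_1^{n+1}$. Hence all explicit $y$-derivatives grow at most polynomially in $s$.

We show by induction on $n\ge1$ that $(\dot U,\dot z)=\partial_y^n(U,z)$ is tempered. By \eqref{Pi},
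\[
\|\partial_y^nH\|\le C_*e^{-s/2}\|W(s)\|_{C^{n-1}(\Sigma,L^2)},
\]
which is tempered by the induction hypothesis. So $(\dot U,\dot z)$ solves the linearized system at fixed $y$, with tempered sources. By \eqref{lin}, \eqref{G2}, \eqref{U} and $|\chi'|\lesssim\chi^{1/2}$, for $0<\vartheta\le c/4$,
\begin{align*}
|\dot U|_s&\lesssim\int_0^Se^{-c|s-s'|}\big(\delta|\dot U|_{s'}+B(I+\rho)|\dot z|\big)\,ds'+C_*e^{\vartheta s},\\
|\dot z'|&\lesssim B\chi(J/\varepsilon)^{\frac12}\big(|\dot U|_s+(I+\rho)|\dot z|\big)+C_*e^{\vartheta s}.
\end{align*}
The implicit constants here do not depend on $n$ or $\vartheta$. Put
\[
\lambda=B^2\chi(J/\varepsilon)^{\frac12}(I+\rho),\quad\Phi(s)=\exp\Big(\vartheta s+C_1\int_0^s\lambda\Big),\quad d=\sup_{[0,S]}\frac{|\dot z|}\Phi,
\]
where $C_1$ is a large fixed constant. For $\varepsilon$ small, $0\le\Phi'/\Phi\le c/2$. The first inequality and \eqref{conv} then give $|\dot U|_s\lesssim B(I+\rho)\Phi d+C_*e^{\vartheta s}$. The second gives $|\dot z'|\le C\lambda\Phi d+C_*e^{\vartheta s}$. Integrating, we get $d\le(C/C_1)d+C_*$, so $d\le C_*$. By \eqref{L2}, $\int_0^s\lambda\le C_*s^{1/2}$. Thus $(\dot U,\dot z)$ is tempered. These bounds pass to the limit $S\to\infty$.

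Finally, write \eqref{eqq} as $Pq=Vq-\cF q+G$. For $l\ge1$, the right-hand side is bounded in $H^l$ in terms of $\sup_y\|q\|_{H^l}$. The flow of $P$ decays exponentially in $H^{l+1}\times H^l$. By induction on $l$, $\vec q$ is bounded in all Sobolev spaces, and its $y$-derivatives are tempered in them. Derivatives in $s$ are obtained from the system. This proves \eqref{temp}. The bounds on the derivatives of $w$ and $z'$ in $(s,\zeta)$ depend on $\delta$ and $\delta'$, but not on $\varepsilon$. Since $|w|+|z'|\lesssim\varepsilon^{1/2}$, interpolation gives the last assertion of (ii).
\end{proof}

\section{Construction of a solution of the transformed equation}\label{s3}

Let $\bar v=e^{\alpha s}\bar W$. It solves the one-dimensional equation $4\partial_\xi\partial_\eta\bar v=\bar v^p$ in the part $\xi\eta\le1$ of the wedge.

\begin{prop}\label{p:ex}
There exists a smooth function $f$ on $[0,\infty)\times\R\times\Sigma$ such that, for every derivative $\partial$ in $(s,\zeta,y)$ and every $A>0$,
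\begin{equation}\label{flat}
|\partial f|\le Ch^2e^{-As},
\end{equation}
and such that $v=e^{\alpha s}(W+f)$ has the following properties.
\begin{enumerate}
\item It solves \eqref{eqv} at all points where $\tau\le2$ and $J<\varepsilon$.
\item Its Cauchy data at $\tau=1$ extend smoothly to $[-1,1]\times\Sigma$. As $h\to0$, they converge in $C^\infty([-1,1]\times\Sigma)$ to those of $\bar v$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1. Backward energy estimate.}
Let $\cE=h^2\theta e^{-2s}D(1-\Pi_s)W$. By \eqref{Pi} and \eqref{temp}, every derivative of $\cE$ is $O(h^2e^{-As})$ in $L^2(\R\times\Sigma)$, for every $A$. By \eqref{eqW}, property (i) holds if
\begin{equation}\label{eqf}
Pf-h^2e^{-2s}Df=M\big((W+f)^p-W^p\big)+\cE .
\end{equation}
We solve this wave equation backward, with zero data at $s=S$.

Fix finitely many vector fields $\Omega_i$ spanning $T\Sigma$. Let $f_\beta$ range over the derivatives of $f$ of order at most $n$ with respect to $\partial_\zeta$ and the fields $e^{-s}\Omega_i$. By \eqref{temp}, all such derivatives of $W$ are bounded. Set
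\[
E_n=\sum_\beta\int_{\R\times\Sigma}(\partial_sf_\beta)^2+(\partial_\zeta f_\beta)^2+h^2e^{-2s}|\nabla_yf_\beta|^2+f_\beta^2,
\]
where $|\nabla_yf_\beta|$ is computed in the metric $g_{hx\theta}$. The commutators of these derivatives with $P-h^2e^{-2s}D$ produce terms of size $O(E_n^{1/2})$ in $L^2$. The Gagliardo--Nirenberg inequalities hold uniformly on the dilated manifolds $\R\times e^s\Sigma$. Hence, as long as $|f|\le1$,
\[
|E_n'|\le C_nE_n+C_{n,A}h^2e^{-As}E_n^{1/2}.
\]
Taking $A>C_n$ and integrating from $S$, we get $E_n^{1/2}\le C_{n,A}h^2e^{-As}$. Since $\|f\|_{L^\infty}\le Ce^{Ns}E_N^{1/2}$, the bound $|f|\le1$ persists down to $s=0$ when $h$ is small. This condition on $h$ does not depend on $n$ or $S$. Letting $S\to\infty$ along a subsequence, and using \eqref{eqf} for the $s$-derivatives, we obtain \eqref{flat}.

\medskip
\textbf{Step 2. Smoothness at the boundary of the wedge.}
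We treat the side $\xi=0$. Since $e^{-2s}=\xi\eta$, the function $e^{\alpha s}f$ is smooth and vanishes to infinite order there. So it suffices to consider $\tilde v=e^{\alpha s}W$. Let $\eta_1=e^{z_k^0+\ell+2}$. On $\{0<\xi\le1/\eta_1,\ 1\le\eta\le\eta_1\}$ we have $\cA=0$, so
\begin{equation}\label{null}
4\partial_\xi\partial_\eta\tilde v=M\tilde v^p+h^2\theta D\tilde v-e^{(\alpha+2)s}\cE .
\end{equation}
The coefficients and the last term are smooth up to $\xi=0$. On $\eta=\eta_1$, Proposition~\ref{p:ans}(i) gives $\tilde v=\phi(\frac12(e^{z_k^0}\xi+e^{-z_k^0}\eta))$, which is also smooth up to $\xi=0$.

Call \emph{conormal} the products of $\xi\partial_\xi$, $\partial_\eta$ and $\partial_y$. By \eqref{temp} and $\alpha\le1$, all conormal derivatives of $\tilde v$ are $O(\xi^{-2/3})$. In particular $D\tilde v$ is integrable in $\xi$. Moreover $\tilde v^{p-1}\le C/\xi$, since $W$ is bounded. Integrating \eqref{null}, we get
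\[
|\tilde v(\xi,\eta)|\le C+C\int_\xi^{1/\eta_1}\!\!\int_\eta^{\eta_1}|\tilde v(\xi',\eta')|\,d\eta'\,\frac{d\xi'}{\xi'} .
\]
By iteration, $|\tilde v|\le C\sum_j(C|\log\xi|)^j/(j!)^2$, which is $O(\xi^{-\vartheta})$ for every $\vartheta>0$.

Let $\mathcal N$ be the algebra of functions whose conormal derivatives are all $O(\xi^{-\vartheta})$ for every $\vartheta>0$. Interpolation on unit boxes in $(\log\xi,\eta,y)$ shows that $\tilde v\in\mathcal N$. Suppose that $\partial_\xi^i\tilde v\in\mathcal N$ for $i\le j$. Applying $\partial_\xi^j$ to \eqref{null} and integrating from $\eta_1$, we find $\partial_\xi^{j+1}\tilde v\in\mathcal N$. One more integration in $\xi$ shows that all derivatives of $\tilde v$ are bounded, uniformly in $h$. Together with Proposition~\ref{p:ans}(ii) and (iv), this proves~(ii).
\end{proof}

\section{Proof of Theorem~\ref{TH}}\label{s4}

Let $\Lambda_{s,z}$ be the linear map of the $(\tau,x)$ plane given by
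\[
(\xi,\eta)\mapsto(e^{-s-z}\xi,\ e^{-s+z}\eta).
\]
It is the product of a dilation and a Lorentz boost, and it translates the hyperbolic coordinates by $(s,z)$. We use the integer $n$, the constants $\gamma,\sigma,\sigma'$, the ball $\cB=\cB_{1/10}$ and the compact set $\cC$ of Lemma~\ref{l:edge}. They depend only on $N$ and $p$. We take $\sigma$ so small that
\begin{equation}\label{signs}
\|u-\phi\|_{H^n(\cB)}\le\sigma\quad\Longrightarrow\quad u>0,\ \partial_\xi u<0,\ \partial_\eta u<0\ \text{ on }\cB .
\end{equation}
We give the arguments for the side $x>0$. The side $x<0$ is symmetric, with $z_1$ and $e_1\phi$ in place of $z_k$ and $\phi$.

\subsection{Extension of the one-dimensional solution}\label{s41}
Set $\bar v_s=e^{-\alpha s}\bar v\circ\Lambda_{s,\bar z_k(s)}$. By Proposition~\ref{p:ans}(ii) and \eqref{RR}, $\bar v_s\to\phi$ with all derivatives as $\varepsilon\to0$. The convergence is uniform in $s$ and on compact subsets of the open wedge, at the points where $\bar v_s$ is defined.

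Let $s_0=\ell+2$. By Proposition~\ref{p:ans}(i), $\bar v_0=\phi$ on the segment $\eta=e^{s_0}$, $0<\xi\le e^{-s_0}$. We extend $\bar v_0$ to $\xi\le0$ by solving the characteristic initial value problem with the following data: $\phi$ on $\eta=e^{s_0}$, and $\bar v_0$ on $\xi=e^{-s_0}$. Let $\tau_0=\gamma e^{-s_0}/2$. By continuous dependence, for small $\varepsilon$ the solution exists on the compact set
\[
\{\xi\le e^{-s_0},\ \tau_0\le\eta\le e^{s_0},\ \tau\ge\tau_0\},
\]
and it converges there to $\phi$ in $C^\infty$ as $\varepsilon\to0$. So for small $\varepsilon$,
\begin{equation}\label{edge0}
\|\bar v_s-\phi\|_{H^n(\cB)}\le\sigma/2
\end{equation}
for $s_0\le s\le s_0+|\log\gamma|$. Also $\|\bar v_s-\phi\|_{C^n(\cC)}\le\sigma'$ for all $s\ge s_0$. The function $\bar v_{s+|\log\gamma|}$ is obtained from $\gamma^\alpha\bar v_s(\gamma\,\cdot)$ by a boost of rapidity at most $\varepsilon^{1/2}|\log\gamma|$. So Lemma~\ref{l:edge}(i) shows by induction that \eqref{edge0} holds for all $s\ge s_0$, if $\varepsilon$ is small.

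The images by $\Lambda_{s,\bar z_k(s)}$ of the center of $\cB$ cover the segment $\xi=0$, $0<\eta\le3$, since $z_k^0$ is large. By \eqref{signs}, $\bar v$ is smooth near this segment, with $\bar v>0$ and $\partial_\xi\bar v<0$. We keep the Cauchy data of $\bar v$ at $\tau=1$ for $|x|\le1+a$, where $a>0$ is small. We extend them smoothly to $x\ge1+a$, keeping these two inequalities, so that they equal the data of $\phi$ for $x\ge2$. From now on, $\bar v$ is the solution with these data on $\R$. Choose $s_*\ge s_0$ such that
\begin{equation}\label{sstar}
e^{-s+z_k^0+\varepsilon^{1/2}s}\le a/10\quad\text{for }s\ge s_* .
\end{equation}
By finite speed of propagation, \eqref{edge0} still holds for $s\ge s_*$.

\begin{lem}\label{l:1d}
Every $x\ne0$ is an ODE point of $\bar v$.
\end{lem}

\begin{proof}
Lemma~\ref{l:edge}(ii), applied to $\bar v_s$ as $s\to\infty$, gives blow-up points with $\xi<0<\eta$ that tend to the origin. Along the blow-up curve, $\eta$ and $-\xi$ are nondecreasing functions of $x$. So the part $x>0$ of this curve lies in $\{\xi<0<\eta\}$.

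In this region $\bar v>0$, by a continuity argument. Indeed, as long as $\bar v\ge0$, the equation $4\partial_\eta\partial_\xi\bar v=\bar v^p$ propagates $\partial_\xi\bar v<0$ from $\tau=1$. Then $\bar v$ increases towards the future along the lines $\eta=\mathrm{const}$, starting from its positive values on $\xi=0$ and on $\tau=1$. We conclude by Theorem~\ref{t:MZ}.
\end{proof}

\subsection{Choice of a solution of the nonlinear wave equation}
Let $v$ be given by Proposition~\ref{p:ex}. We extend the Cauchy data of $v-\bar v$ from $|x|\le1$ to functions supported in $|x|\le2$, by a fixed continuous extension operator~\cite{Se}, and we add the data of $\bar v$. We return to the original variables by \eqref{uv}, with $m(hx,y)$ replaced by $m(hx\chi(|x|),y)$. The resulting data are constant for $x\ge2$ and for $x\le-2$, and we extend them by these constants to the two sides of $\Sigma$. Let $u$ be the corresponding solution of \eqref{wave}.

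For $y\in\Sigma$ and $x'\in T_y\Sigma\simeq\R^{N-1}$, we define
\[
u_{s,z,y}(\tau,x,x')=(he^{-s})^\alpha u\big(h(1-\tilde\tau),\ y+h\tilde x\nu(y)+he^{-s}x'\big),\quad(\tilde\tau,\tilde x)=\Lambda_{s,z}(\tau,x).
\]
This is again a solution of \eqref{wave}. By Proposition~\ref{p:ex}(ii), as $h\to0$, uniformly in $y$,
\begin{equation}\label{data}
(u_{0,0,y},\partial_\tau u_{0,0,y})|_{\tau=1}\to(\bar v,\partial_\tau\bar v)|_{\tau=1}\quad\text{in }C^\infty_{\rm loc}(\R^N).
\end{equation}
Let $\cG_b$ be the set of $(s,y)$ such that $J(s',y)\le b\varepsilon$ for all $s'\le s$. By \eqref{J} and Proposition~\ref{p:ans},
\begin{equation}\label{dJ}
\partial_s\log J\le2\varepsilon^{1/2},\quad|\nabla_y\log J|\le Ce^s .
\end{equation}

\begin{lem}\label{l:agree}
Every point $(s,\zeta,y)$ of the wedge with $\tau\le1$ and $(s,y)\in\cG_{3/4}$ lies in the domain of $u$, and \eqref{uv} holds at this point.
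\end{lem}

\begin{proof}
In our coordinates the Minkowski metric is $-h^2d\xi\,d\eta+g_r$. Let $(\xi',\eta',y')$ be a point of the backward light cone with $t\ge0$. Then $\xi'\ge\xi$ and $\eta'\ge\eta$, so this point is in the wedge and $s'\le s$. By the Cauchy--Schwarz inequality along a causal curve,
\[
\dist(y,y')\le Ch\sqrt{\xi'\eta'}=Che^{-s'}.
\]
By \eqref{dJ}, $J(s',y')\le\frac34\varepsilon e^{Ch}<\varepsilon$. So $h^{-\alpha}mv$ solves \eqref{wave} near the whole closed cone, with the same data as $u$.
\end{proof}

Suppose that $s\ge s_*$ and $|z|\le z_k^0+\varepsilon^{1/2}s$. For bounded $(\tau,x,x')$, the point $y+h\tilde x\nu(y)+he^{-s}x'$ has normal coordinates $\tilde x+O(he^{-2s})$ and $y+O(he^{-s})$. The map $\Lambda_{s,z}^{-1}$ magnifies the first error by at most $e^{s+|z|}$. Let $(s',\zeta')$ be the hyperbolic coordinates of $(\tau,x)$. Using \eqref{sstar}, \eqref{temp} and \eqref{flat}, we obtain
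\begin{equation}\label{comp}
u_{s,z,y}(\tau,x,x')=e^{\alpha s'}W(s+s',z+\zeta',y)+O(h).
\end{equation}
This holds with any number of derivatives, uniformly on compact subsets of $\{|x|<\tau\}$, at all points covered by Lemma~\ref{l:agree}.

\subsection{Blowup near the boundary of the wedge}\label{s43}
We claim that
\begin{equation}\label{edge}
\|u_{s,z_k(s,y),y}-\phi\|_{H^n(\cB)}\le\sigma\quad\text{for all }(s,y)\in\cG_{2/3}\text{ with }s\ge s_* .
\end{equation}
For such $(s,y)$, \eqref{dJ} and \eqref{sstar} show that all points of $\cC$ are covered by Lemma~\ref{l:agree}. So $\|u_{s,z_k,y}-\phi\|_{C^n(\cC)}\le\sigma'$, by \eqref{comp}, Proposition~\ref{p:ans}(ii) and \eqref{RR}. For $s\le s_*+|\log\gamma|$ and $h$ small, \eqref{edge} follows from \eqref{edge0}, \eqref{data} and Proposition~\ref{p:ans}(iv). For larger $s$ it follows by induction from Lemma~\ref{l:edge}(i), as in Section~\ref{s41}.

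Fix $y$, and consider the curve cut by the blow-up surface in the $(\tau,x)$ plane over $y$. Let $s_*\le s\le s_2(y)$, $s<\infty$. By Lemma~\ref{l:edge}(ii), the curve meets the line $\eta=\gamma e^{-s+z_k}$, and every point of intersection $P_s^+$ is an ODE point with
\begin{equation}\label{Ps}
\eta=\gamma e^{-s+z_k(s,y)},\quad\tfrac45\gamma\le-\xi\,e^{s+z_k(s,y)}\le\tfrac65\gamma .
\end{equation}
Since $\eta$ is monotone along the curve, these points fill an arc. On the side $x<0$ we obtain points $P_s^-$ in the same way.

Suppose that $y\in K$. Then $s_2=\infty$ and $P_s^\pm\to0$ as $s\to\infty$, so $T(y)=h$. Since $z_k\to\infty$, we have $\xi/\eta\to0$ at $P_s^+$. Likewise $\eta/\xi\to0$ at $P_s^-$. This is Theorem~\ref{TH}(ii), and it shows that $K\subset\cS$. Theorem~\ref{TH}(iii) follows from Lemma~\ref{l:agree}, Proposition~\ref{p:ans}(iii) and \eqref{flat}.

Now let $y$ be arbitrary. The points of the curve beyond $P^\pm_{s_*}$ satisfy $|x|\ge x_*:=\gamma e^{-s_*}/2$. For small $h$, all points with $x_*\le|x|\le10$ are ODE points. Otherwise we could take a sequence of exceptions with $h\to0$ and $x$ convergent, contradicting \eqref{data}, Lemma~\ref{l:1d} and Lemma~\ref{l:stab}. If $\dist(X,\Sigma)\ge10h$, then $u=\pm\phi(h-t)$ near $X$.

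It only remains to treat, for $y\notin K$, the arc between $P^-_{s_2}$ and $P^+_{s_2}$.

\subsection{Merging of two solitons and end of the proof}
Here $k=3$. Suppose for contradiction that there are $h_i\to0$, $y_i\notin K$, and points on the corresponding arcs which are not ODE points. Write $s_2=s_2(y_i)$, and set
\[
\zeta_i=\tfrac12(z_1+z_3)(s_2,y_i),\quad u_i=u_{s_2,\zeta_i,y_i}.
\]
Since $J=\varepsilon/2$ at $s_2$ and $s_2-s_1\to\infty$, \eqref{J} gives $e^{-\alpha(z_3-z_1)(s_2)}\to\varepsilon/2$. By \eqref{Ps}, the exceptional points $P_i$ are therefore bounded in the coordinates of $u_i$. We pass to subsequences freely, and assume that $P_i\to P_\infty$.

\medskip
\textbf{Step 1. The limit in the wedge.}
By Proposition~\ref{p:ans}, locally uniformly for $s\le0$,
\[
z_j(s_2+s,y_i)-\zeta_i\to z_j^\infty(s)\ \ (j=1,3),\quad W(s_2+s,\zeta_i+\zeta,y_i)\to W_\infty(s,\zeta).
\]
The functions $z_j^\infty$ are $\varepsilon^{1/2}$-Lipschitz. The function $W_\infty$ is bounded with all its derivatives, and $PW_\infty=W_\infty^p$. Duhamel's formula from $s=-\infty$ gives
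\begin{equation}\label{duh}
W_\infty(s,\zeta)=\frac12\int_0^\infty e^{-\alpha s'}\int_{\zeta-s'}^{\zeta+s'}W_\infty^p(s-s',\zeta')\,d\zeta'\,ds' .
\end{equation}
Since $R_2\to0$ and $e_1=e_3=1$, the number $w_-=\sup\max(-W_\infty,0)$ is at most $\varepsilon^{1/2}$. By \eqref{duh}, $w_-\le\alpha^{-2}w_-^p$. Hence $w_-=0$. Differentiating \eqref{duh}, we also get $(\partial_s+\alpha\pm\partial_\zeta)W_\infty\ge0$.

By \eqref{comp}, $u_i$ converges to $u_\infty=e^{\alpha s}W_\infty$ in the part $\xi\eta>1$ of the wedge. There $u_\infty$ is independent of $x'$, and
\begin{equation}\label{pos}
u_\infty\ge0,\quad\partial_\xi u_\infty\le0,\quad\partial_\eta u_\infty\le0 .
\end{equation}

\medskip
\textbf{Step 2. The limit near the boundary of the wedge.}
Fix $s\le0$ and $x_0'\in\R^{N-1}$. Let $y_i'$ be the projection of $y_i+h_ie^{-s_2}x_0'$ on $\Sigma$. By \eqref{dJ}, $(s_2+s,y_i')\in\cG_{2/3}$ for large $i$, so \eqref{edge} applies at this point. The normals at $y_i$ and $y_i'$ differ by $O(h_ie^{-s_2})$, and the boost magnifies such errors by at most $e^{2|\zeta_i|}\le Ce^{s_2/2}$. So the frame used in \eqref{edge}, written in the coordinates of $u_i$, converges to $\Lambda_{s,z_3^\infty(s)}$ in $(\tau,x)$ and to $x'\mapsto x_0'+e^{-s}x'$. Hence the $u_i$ are locally bounded in $H^n$ on the image of $\cB$ by this limit frame. The limit $u_\infty$ extends to all these images, and satisfies \eqref{edge} in the limit frames.

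Given a large $\tau$, choose $s$ with $e^{-s+z_3^\infty(s)}=\tau$. Then $e^{-s}$ and $e^{-s-z_3^\infty(s)}$ are at least $\tau^{3/4}$. As $x_0'$ varies, the images of $\cB$ cover the set $|\xi|\le\tau^{1/2}$ at time $\tau$. Let $n'=n-N-1$. We conclude that $u_i\to u_\infty$ in $C^{n'}_{\rm loc}$ on $\{|x|<\tau+\tau^{1/2}\}$ for $\tau$ large, and that \eqref{pos} holds there, by \eqref{signs}. Moreover
\begin{equation}\label{far}
u_\infty^{p-1}\le C\tau^{-\frac32},\quad|\nabla_{\tau,X}^{n'}u_\infty|\le C\tau^{-\frac{3n'}4}\quad\text{if }\big||x|-\tau\big|<\tau^{\frac12}.
\end{equation}

\medskip
\textbf{Step 3. The limit is one-dimensional.}
Fix $A\ge1$, and let $\tau_1>A^2$ be large. Let $g$ be a first derivative of $u_\infty$ with respect to $x'$. It solves $(\partial_{\tau\tau}-\Delta)g=pu_\infty^{p-1}g$, and it vanishes for $|x|\le\tau-1$. For $\tau\ge\tau_1$ and $x_0'\in\R^{N-1}$, set
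\[
E(\tau)=\int_{|X-(0,x_0')|<\tau+A}|\nabla_{\tau,X}g|^2\,dX .
\]
On this ball, $g$ is supported in $\tau-1\le|x|\le\tau+A$. Poincar\'e's inequality in $x$ gives $\int g^2\le(A+1)^2E$. By \eqref{far} and the energy inequality in a light cone,
\[
E(\tau)\le E(\tau_2)+C_A\int_\tau^{\tau_2}(\tau')^{-\frac32}E(\tau')\,d\tau'\quad\text{for }\tau_1\le\tau\le\tau_2 .
\]
So $E(\tau_1)\le C_AE(\tau_2)$. On the other hand, Taylor's formula from $|x|=\tau_2-1$ and \eqref{far} give $E(\tau_2)\le C_A\tau_2^{N-1-3n'/2}$, which tends to $0$ as $\tau_2\to\infty$. Hence $E(\tau_1)=0$. Thus the Cauchy data of $u_\infty$ at $\tau_1$ depend only on $x$, for $|x|<\tau_1+A$.

\medskip
\textbf{Step 4. Conclusion.}
Take $A$ much larger than $|P_\infty|$. Multiply these data by a nonnegative cut-off function supported in $|x|<\tau_1+A$ and equal to $1$ for $|x|\le\tau_1+A-1$. Let $v_\infty$ be the corresponding one-dimensional solution. By \eqref{pos}, its initial position and its initial velocity towards the future are nonnegative. So $v_\infty\ge0$, by d'Alembert's formula.

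The point $P_\infty$ is not in the domain of $v_\infty$, since otherwise $P_i$ would be in the domain of $u_i$ for large $i$. So $v_\infty$ blows up over the position of $P_\infty$, no later than $P_\infty$. By Theorem~\ref{t:MZ}, this is an ODE point of $v_\infty$. By Lemma~\ref{l:stab}, $P_i$ is an ODE point of $u_i$ for large $i$, a contradiction. This proves Theorem~\ref{TH}(i), and hence $\cS=K$. \qed

\appendix
\section{Two lemmas on ODE points}

We use coordinates $(\tau,X)$ with $X=(x,x')\in\R\times\R^{N-1}$, and we set $\mathbf e=(1,0)\in\R^N$.

\begin{lem}\label{l:stab}
Let $v$ be a one-dimensional solution of class $C^{N+3}$, with an ODE point $(\tau_0,x_0)$. Let $u_i$ be smooth solutions on $\R^{1+N}$. Suppose that their Cauchy data at some time $\tau_1>\tau_0$ converge to those of $v$ in $C^{N+2}$, on a neighborhood of $\{|X-x_0\mathbf e|\le\tau_1-\tau_0\}$. If $X_i\to x_0\mathbf e$, then $X_i$ is an ODE point of $u_i$ for large $i$.
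\end{lem}

\begin{proof}
We may assume that $(\tau_0,x_0)=0$. We have $|v|\le C\tau^{-\alpha}$ on a truncated cone $|x|\le R\tau$ with $R>1$. Integrating $4\partial_\xi\partial_\eta v=v^p$ along characteristics, we find by induction that $|\partial^jv|\le C\tau^{-\alpha-j}$ there, for $j\le N+2$. So the convergence in Definition~\ref{d:ode} holds in $C^{N+1}_{\rm loc}$.

After a boost, and possibly a change of sign, the limit is $\phi$. Thus there is $b\in(0,1)$ such that, after a suitable dilation, the data of $v$ on $\{\tau=1,\ |X|\le1+3b\}$ are as close as we wish to those of $\phi$ in $H^N\times H^{N-1}$. By continuous dependence, the same is true of $u_i$ for large $i$.

We apply Theorem~\ref{t:Os} with $R=1+b$ and $a=b/10$, centered at each point of $\{|X|\le b\}$. Over this ball, the blow-up surface of $u_i$ lies in $\{|\tau|\le b/10\}$ and consists of ODE points. In the new frame, the line over $X_i$ is time-like and passes close to the origin. So it crosses this part of the surface.
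\end{proof}

The second lemma propagates closeness to $\phi$ along the null line $x=\tau$, $x'=0$, given information strictly inside the wedge. Let $\cB_a$ be the open ball of $\R^{1+N}$ with center $(1,\mathbf e)$ and radius $a$.

\begin{lem}\label{l:edge}
Let $n=4N+10$. There exist $\gamma\in(0,1)$ and a compact set $\cC\subset\{|x|<\tau\le1\}$ such that, for every small $\sigma>0$, there is $\sigma'>0$ with the following property. Let $u$ be a smooth solution defined on $\cB_{1/10}\cup\cC$, with
\[
\|u-\phi\|_{H^n(\cB_{1/10})}\le\sigma,\quad\|u-\phi\|_{C^n(\cC)}\le\sigma' .
\]
Then the following hold.
\begin{enumerate}
\item The function $\gamma^\alpha u(\gamma\,\cdot)$ is defined on $\cB_{1/5}$, and $\|\gamma^\alpha u(\gamma\,\cdot)-\phi\|_{H^n(\cB_{1/5})}\le\sigma/4$.
\item The line $\{\tau+x=\gamma,\ x'=0\}$ meets the blow-up surface of $u$, and does so only at ODE points with $|\tau|\le\gamma/10$.
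\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma\le10^{-3}$, $\sigma'\le\sigma$ and
\[
\cC=\{\gamma/2\le\tau\le1,\ |x|\le\tau-\gamma/4,\ |x'|\le2\}.
\]
Constants $C$ in this proof are independent of $\gamma$. Put $w=u-\phi$. By Fubini's theorem, there is $\tau_1\in[\frac{99}{100},1]$ such that the Cauchy data of $w$ at $\tau_1$ have norm at most $C\sigma$ in $H^n\times H^{n-1}$ of $\{|X-\mathbf e|\le\frac1{11}\}$.

Consider the ball $B_1=\{|X-\gamma\mathbf e|\le\tau_1+\gamma/2\}$. Its points with $x\ge\tau_1-\gamma/2$ satisfy $|x'|\le2\gamma^{1/2}$, hence $|X-\mathbf e|<\frac1{11}$. Its other points lie in the section $\tau=\tau_1$ of $\cC$. So the data of $w$ have norm at most $C\sigma$ on $B_1$. We extend them to $\R^N$ with the same bound, and we solve
\[
\partial_{\tau\tau}w-\Delta w=(\phi+w)^p-\phi^p .
\]
By finite speed of propagation, $u=\phi+w$ on $\{|X-\gamma\mathbf e|<\tau+\gamma/2\}$, as long as $w$ exists.

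The linearized equation has the potential $(\alpha+1)(\alpha+2)\tau^{-2}\le6\tau^{-2}$. Its energy $E=\int(\partial_\tau w)^2+|\nabla w|^2+\tau^{-2}w^2$ satisfies $|E'|\le9E/\tau$. The potential does not depend on $X$, so all space derivatives obey the same bound. Therefore, if $\sigma$ is small in terms of $\gamma$, the nonlinear solution exists for $\gamma/2\le\tau\le\tau_1$, and
\[
\|(w,\partial_\tau w)(\tau)\|_{H^n\times H^{n-1}}\le C\gamma^{-5}\sigma .
\]
Let $w_\gamma=\gamma^\alpha w(\gamma\,\cdot)$. For $\frac45\le\tau\le\frac65$, it follows that
\[
\|\nabla^nw_\gamma(\tau)\|_{L^2}+\|\nabla^{n-1}\partial_\tau w_\gamma(\tau)\|_{L^2}\le C\gamma^{n-\frac N2-5}\sigma\le C\gamma\sigma .
\]
The lower order norms are controlled from inside the wedge. Indeed, at these times the ball $\{|X-\mathbf e/2|\le\frac1{20}\}$ lies in $\gamma^{-1}\cC$, so $|w_\gamma|+|\partial_\tau w_\gamma|\le C\sigma'$ on it. By Poincar\'e's inequality,
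\[
\|(w_\gamma,\partial_\tau w_\gamma)(\tau)\|_{H^n\times H^{n-1}(|X-\mathbf e|<1)}\le C(\gamma\sigma+\sigma').
\]
The equation gives the same bound for the other time derivatives. We obtain (i) by choosing first $\gamma$, then $\sigma$, and then $\sigma'$ small.

For (ii), we apply Theorem~\ref{t:Os} on the slice $\tau=\tau_1$, with $R=1+\gamma/8$ and $a=\gamma/100$, centered at each point of $B_2=\{|X-\gamma\mathbf e|\le\gamma/8\}$. The required balls lie in $B_1$. So for small $\sigma$, the blow-up surface over $B_2$ lies in $\{|\tau|\le\gamma/100\}$ and consists of ODE points. The line in (ii) stays over $B_2$ for $|\tau|\le\gamma/10$, and in this range it passes from the domain to the strict future of the surface. Since the surface is $1$-Lipschitz, the line cannot meet it elsewhere.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, \emph{Blowup for nonlinear hyperbolic equations}, Birkh\"auser, Boston, 1995.

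\bibitem{CF} L. Caffarelli and A. Friedman, The blow-up boundary for nonlinear wave equations, Trans. Amer. Math. Soc. 297 (1986).

\bibitem{CMZ0} T. Cazenave, Y. Martel and L. Zhao, Solutions blowing up on any given compact set for the energy subcritical wave equation, J. Differential Equations 268 (2020).

\bibitem{CMZ} T. Cazenave, Y. Martel and L. Zhao, Solutions with prescribed local blow-up surface for the nonlinear wave equation, Adv. Nonlinear Stud. 19 (2019).

\bibitem{CMY} R. C\^ote, Y. Martel and X. Yuan, Long-time asymptotics of the one-dimensional damped nonlinear Klein--Gordon equation, Arch. Ration. Mech. Anal. 239 (2021).

\bibitem{CZ} R. C\^ote and H. Zaag, Construction of a multisoliton blowup solution to the semilinear wave equation in one space dimension, Comm. Pure Appl. Math. 66 (2013).

\bibitem{IN} K. Ishizuka and K. Nakanishi, Global dynamics around 2-solitons for the nonlinear damped Klein--Gordon equations, arXiv:2109.03737.

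\bibitem{KL} I. Kadar and W. Li, Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations, arXiv:2602.02715.

\bibitem{Ki} S. Kichenassamy, \emph{Fuchsian reduction}, Birkh\"auser, Boston, 2007.

\bibitem{KiLi} S. Kichenassamy and W. Littman, Blow-up surfaces for nonlinear wave equations I, II, Comm. Partial Differential Equations 18 (1993).

\bibitem{KV} R. Killip and M. Visan, Smooth solutions to the nonlinear wave equation can blow up on Cantor sets, arXiv:1103.5257.

\bibitem{MZ1} F. Merle and H. Zaag, Existence and universality of the blow-up profile for the semilinear wave equation in one space dimension, J. Funct. Anal. 253 (2007).

\bibitem{MZ2} F. Merle and H. Zaag, Openness of the set of non-characteristic points and regularity of the blow-up curve for the 1D semilinear wave equation, Comm. Math. Phys. 282 (2008).

\bibitem{MZ5} F. Merle and H. Zaag, Blow-up behavior outside the origin for a semilinear wave equation in the radial case, Bull. Sci. Math. 135 (2011).

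\bibitem{MZ3} F. Merle and H. Zaag, Existence and classification of characteristic points at blow-up for a semilinear wave equation in one space dimension, Amer. J. Math. 134 (2012); arXiv:0811.4068.

\bibitem{MZ4} F. Merle and H. Zaag, Isolatedness of characteristic points at blowup for a 1-dimensional semilinear wave equation, Duke Math. J. 161 (2012).

\bibitem{MZ6} F. Merle and H. Zaag, On the stability of the notion of non-characteristic point and blow-up profile for semilinear wave equations, Comm. Math. Phys. 333 (2015).

\bibitem{MZ7} F. Merle and H. Zaag, Blowup solutions to the semilinear wave equation with a stylized pyramid as a blowup surface, Comm. Pure Appl. Math. 71 (2018).

\bibitem{Os} M. Ostermann, Stable blowup for focusing semilinear wave equations in all dimensions, Trans. Amer. Math. Soc. 377 (2024); arXiv:2304.08187.

\bibitem{Se} R. Seeley, Extension of $C^\infty$ functions defined in a half space, Proc. Amer. Math. Soc. 15 (1964).

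\bibitem{Za} H. Zaag, Soliton resolution at blow-up for the subconformal nonlinear wave equation, arXiv:2609.17245.

\end{thebibliography}

\end{document}
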